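\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{nb}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tX}{\widetilde{\mathcal{X}}}
\newcommand{\tw}{\widetilde{\omega}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Li}{\Lambda^{\mathrm{inv}}}

\begin{document}

\title[The Gamma conjecture via SYZ]
{The Gamma conjecture for Gross--Siebert mirror pairs via SYZ transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Strominger--Yau--Zaslow transformation over affine manifolds with simple singularities and boundary. We use it to prove, in every dimension, the Gamma conjecture for the periods of Gross--Siebert mirrors over the zero section and over tropical cycles with invariant framings.
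\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Strominger, Yau and Zaslow \cite{SYZ} proposed that mirror manifolds $X$ and $Y$ carry dual torus fibrations over one affine manifold $B$. When all fibers are smooth, a fiberwise Fourier transform turns the exponential of the symplectic form of $X$ into the holomorphic volume form $\Omega$ of $Y$ \cite{Leung}. Chan and Leung \cite{CL} extended this to toric Fano manifolds, for which $B$ is a polytope and the mirror is a Landau--Ginzburg model $(Y,W)$. Once the exponential is corrected by Maslov index two discs, its transform is $e^W\Omega$. They singled out as the main remaining problem the case in which $B$ has singularities as well as boundary.

On the level of cohomology there is a precise guess for the answer. Let $\hG_X=\prod\Gamma(1+\delta_a)$, where the $\delta_a$ are the Chern roots of $TX$. The \emph{Gamma conjecture}, in the form stated in \cite{AGIS}, predicts that for a maximally degenerating family $Y_t$ mirror to $(X,\omega)$, the cycle $C$ mirror to a $K$-theory class $\mathcal E$ has period
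\begin{equation}\label{conj}
\int_C\Omega=\int_Xt^{-\omega}\,\hG_X\,(2\pi\ii)^{\deg/2}\mathrm{ch}(\mathcal E)+O(t^\epsilon).
\end{equation}
Thus the SYZ transformation should send $t^{-\omega}\hG_X$ to $\Omega$, and the singular fibers should be responsible for the zeta values in $\hG_X$. The conjecture grew out of the term $\zeta(3)e(X)$ found for the quintic in \cite{CdGP}, through the works of Libgober \cite{Lib}, Hosono \cite{Hos}, Iritani \cite{Ir09} and Katzarkov--Kontsevich--Pantev \cite{KKP}.

The known cases mostly rely on a toric ambient space. Iritani treated toric varieties and their Calabi--Yau complete intersections by hypergeometric methods \cite{Ir09,Ir11}. Abouzaid, Ganatra, Iritani and Sheridan \cite{AGIS} gave a tropical proof for ambient line bundles on Batyrev mirror pairs, in which the zeta values appear as errors of tropicalization. See also Yamamoto \cite{Yam} for toric hypersurfaces, Wang \cite{Wang} for local mirror symmetry, and Fang--Wang--Zhou \cite{FWZ} for del Pezzo surfaces. The general SYZ construction with singular fibers is that of Gross and Siebert \cite{GS06,GS10,GS11}. It provides no ambient space and no explicit Picard--Fuchs system. In that setting Ruddat and Siebert \cite{RS} computed the periods over tropical $1$-cycles, which do not see $\hG_X$. The Gamma conjecture for Gross--Siebert mirrors, and its extension to tropical cycles, were raised as open problems in \cite{AGIS}. They are the subject of this paper.\\

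We now state the results; precise definitions are in Subsections \ref{s21} and \ref{s31}. Let $B$ be a compact oriented polarized tropical manifold of dimension $n$, positive and simple. Let $(X,\omega)$ be the general fiber of the toric degeneration with intersection complex $B$. Let $Y_t$ be the fiber of the mirror degeneration, with dual intersection complex $B$ and trivial gluing data. If $\partial B=\emptyset$, both families exist by \cite{GS11,RS}, and $X$ and $Y_t$ are Calabi--Yau orbifolds. If $\partial B\neq\emptyset$, then $X$ has an anticanonical divisor $D$ and $Y_t$ has a superpotential $W$. In that case we assume that analytic families with the Gross--Siebert local models are given.

The first step expresses the characteristic numbers of $X$ through affine volumes.

\begin{prop}\label{p11}
The orbifold $X$ degenerates to a normal crossing union of orbifolds $E_\tau$, one for each cell $\tau$ of $B$, carrying divisors $H_{ij}$ and $D_\kappa$ with the following properties.
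\begin{enumerate}
\item[1.] The Gamma class of the log tangent bundle of $E_\tau$ is
\[
\prod_\kappa\Gamma(1+D_\kappa)\prod_i\frac{\prod_j\Gamma(1+H_{ij})}{\Gamma(1+\sum_jH_{ij})}.
\]
\item[2.] The volume of $E_\tau$ is the affine volume of a handle $R_\tau\subset B$ around $\tau$. Adding small multiples of $H_{ij}$ or $D_\kappa$ to the polarization amounts to moving the singularities or the boundary of $B$ inside $R_\tau$.
\end{enumerate}
\end{prop}

Let $\Li$ be the sheaf of integral tangent vectors on $B$ which are invariant under the local monodromy and tangent to $\partial B$. A class $\alpha\in H^k(B,\bigwedge^k\Li_\Q)$ determines a class $[\alpha]\in H^{2k}(X,\Q)$. It also determines a rational $n$-cycle $\cF(\alpha)$ in $Y_t$, which we call its \emph{SYZ transformation}. The cycle $\cF(1)$ is the zero section, that is, the positive real locus. Our main result is the following.

\begin{thm}\label{main}
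There is $\epsilon>0$ such that the following hold as $t\to0^+$, for every $\alpha\in H^k(B,\bigwedge^k\Li_\Q)$.
\begin{enumerate}
\item[1.] If $\partial B=\emptyset$, then
\[
\int_{\cF(\alpha)}\Omega=(2\pi\ii)^k\int_X[\alpha]\,t^{-\omega}\,\hG_X+O(t^\epsilon).
\]
\item[2.] In general, for every compactly supported smooth function $\chi$ on $\R$,
\[
\int_{\cF(\alpha)}\chi(\mathrm{Re}\,W)\,\Omega=(2\pi\ii)^k\int_X[\alpha]\,t^{-\omega}\,\hG_X\,\widehat\chi(D)+O(t^\epsilon),
\]
where $\widehat\chi(s)=-\Gamma(1+s)^{-1}\int_0^\infty\rho^s\chi'(\rho)\,d\rho$.
\end{enumerate}
\end{thm}

By linearity, part 1 gives \eqref{conj} whenever $\mathrm{ch}(\mathcal E)$ is a sum of classes $[\alpha]$, and in particular for $\mathcal E=\mathcal O_X$. In part 2, let $\chi$ run through cutoffs of $e^{-\rho}$ at larger and larger $\rho$. Then $\widehat\chi\to1$, and we obtain \eqref{conj} for the form $e^{-W}\Omega$, with the integral understood by exhaustion.

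For closed $B$, the groups which compute $H^{k,k}(X)$ in \cite{GS10} are $H^k(B,\iota_*\bigwedge^k\Lambda_\C)$, where $\iota$ is the inclusion of the smooth locus. Our group surjects onto the rational version of this one for $k=0,1,n-1,n$. Indeed, the two sheaves agree for $k\le1$, and they differ only in codimension two. So all tropical $(k,k)$-classes are covered when $n\le3$. For $2\le k\le n-2$ we obtain the products of classes of degree one, but possibly not every class.

The idea of cutting the positive locus into tropical pieces comes from \cite{AGIS}, where the pieces are reassembled in the ambient toric variety by means of Beta integrals. Here we cut $X$ as well, by a semistable reduction, and compare the two sides one piece at a time. The comparison uses two elementary facts about exponential random variables $\xi$ of mean one: the expectation of $\xi^s$ is $\Gamma(1+s)$, and a minimum of independent exponential variables is again exponential. If the singularities of $B$ are moved by the random amounts $\log\xi$, the first fact produces $\hG_X$ and the second produces the wall-crossing functions of $Y_t$.\\

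Section \ref{s2} concerns $X$ and proves Proposition \ref{p11}. In Section \ref{s3} we construct $\cF$ and prove Theorem \ref{main}. Examples are given in Section \ref{s4}, and Section \ref{s5} lists what remains open.

\section{Affine volumes and the Gamma class of $X$}\label{s2}

We first recall the local structure of $B$ and of the degeneration of $X$. We then cut both into handles and compute on each handle.

\subsection{The affine data and the toric degeneration}\label{s21}

Let $(B,\mathcal P,\varphi)$ be a compact oriented polarized tropical manifold \cite{GS11}, positive and simple in the sense of \cite[\S1.5]{GS06}, with locally convex boundary. The cells of $\mathcal P$ are embedded lattice polytopes which meet along faces. We use the following data attached to a cell $\tau$.

\begin{itemize}
\item The tangent lattice $\Lambda_\tau$, the normal lattice $Q_\tau$, and the fan $\Sigma_\tau$ in $Q_{\tau,\R}$ formed by the cells containing $\tau$. Its support is given by primitive inequalities $\ell_1,\dots,\ell_q\ge0$, with $q=0$ for interior cells.
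\item The dual cell $\check\tau=\{b\in Q_{\tau,\R}^*:b\le\varphi\text{ on }|\Sigma_\tau|\}$. Its faces are the duals of the cells containing $\tau$.
\item The monodromy polytopes $\Delta_1,\dots,\Delta_p\subset\Lambda_{\tau,\R}$, and convex integral piecewise linear functions $\psi_1,\dots,\psi_p$ on $\Sigma_\tau$. The normal fan of $\tau$ refines that of $\Delta_i$, so each vertex $v$ of $\tau$ determines a vertex $m_{i,v}$ of $\Delta_i$.
\end{itemize}

Fix a maximal cell $\sigma\supset\tau$, regarded as a polytope in $\Lambda_{\sigma,\R}$. Normalize $\psi_i$ to vanish on the cone of $\sigma$, and write
\[
\psi_i(x)=\max_j\big(-\langle n_{ij},x\rangle\big),
\]
where the $-n_{ij}$ are its distinct slopes. Let $y_v$ be the chart on the open star of $v$ which extends the inclusion of $\sigma$, and let $x$ denote the image of $y_v-v$ in $Q_{\tau,\R}$. The meaning of the monodromy data is that, on the open star of $\tau$,
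\begin{equation}\label{affine}
y_v-\sum_i\psi_i(x)\,m_{i,v}\quad\text{is independent of the vertex }v\in\tau.
\end{equation}
On $Q_\tau\oplus\Z\oplus\Z^p$, with coordinates $(x,s,r)$, consider the linear functions
\begin{equation}\label{horiz}
\nu_{ij}=r_i+\langle n_{ij},x\rangle,\qquad\ell_\kappa(x).
\end{equation}
For interior cells, simplicity implies that they are linearly independent. For boundary cells we require this as part of simplicity.

We consider a proper flat analytic family $\cX$ over a disc with coordinate $u$, together with a divisor $\mathcal D$, satisfying the following conditions.

\begin{itemize}
\item[(X1)] The central fiber $X_0$ is the reduced union of the projective toric varieties $X_\sigma$, glued along the $X_\tau$. It has an ample line bundle $\mathcal L$ whose restriction to $X_\sigma$ has polytope $\sigma$.
\item[(X2)] For each $\tau$ there are Laurent polynomials $g_i$ with Newton polytopes $\Delta_i$. Their divisors $Z_i\subset X_\tau$ are smooth and mutually transverse on each torus orbit.
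\item[(X3)] Near each point of the open orbit $X_\tau^\circ$, the family is isomorphic to the pullback of $\mathrm{Spec}\,\C[P_\tau]\to\C^p$ under $(g_i):X_\tau^\circ\to\C^p$, where
\[
P_\tau=\{(x,s,r):x\in|\Sigma_\tau|,\ s\ge\varphi(x),\ r_i\ge\psi_i(x)\}.
\]
The isomorphism matches the strata and the $Z_i$. The function $u$ is the monomial $(0,1,0)$, and $\mathcal D$ is the sum of the toric divisors given by the $\ell_\kappa$.
\end{itemize}

For closed $B$ these are the local models of \cite[Construction 2.1 and Theorem 2.6]{GS10}; see Remark \ref{exist}. By (X2), each model is locally a toric variety times a smooth factor. Since the functions \eqref{horiz} are independent, the general fiber $X$ is an orbifold and $D=\mathcal D\cap X$ has normal crossings. We write $\omega$ for $c_1(\mathcal L)\in H^2(X_0)=H^2(\cX)$ and for its restriction to $X$. Characteristic classes are those of orbifold bundles, taken in ordinary cohomology.

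\subsection{Cutting $B$ and $X$ into handles}\label{s22}

A base change in $u$ multiplies $\varphi$ by an integer and does not change $X$. So we may choose a lattice point $b_\tau$ in the relative interior of every dual cell $\check\tau$. For $\tau'\subset\tau$, the difference $b_\tau-b_{\tau'}$ is a well defined element of $Q_{\tau'}^*$, and its minimum on $\tau$ is attained exactly along $\tau'$. Choose rational numbers
\[
1\gg a_0\gg a_1\gg\dots\gg a_{n-1}>a_n=0
\]
one after another, and put $a_\tau=a_{\dim\tau}$.

Let $L>0$, and let $\theta=(\theta_1,\dots,\theta_p)$ be functions on $Q_{\tau,\R}$. For $y\in\Lambda_{\sigma,\R}$, let $x\in Q_{\tau,\R}$ now denote the image of $y-Lv$, for any vertex $v$ of $\tau$. Define $R_\tau(L,\theta)\subset\Lambda_{\sigma,\R}$ by the inequalities
\begin{equation}\label{ineq}
\Big\langle b_\tau-b_{\tau'},\ y+\sum_i\theta_i(x)m_{i,v}-Lv\Big\rangle\ \ge\ L(a_{\tau'}-a_\tau).
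\end{equation}
Here $\tau'\ne\tau$ runs over the cells contained in or containing $\tau$, and $v$ is any vertex of $\tau\cap\tau'$. The inequalities with $\tau'\supset\tau$ involve only $x$. They define a polyhedron $LK_\tau\subset Q_{\tau,\R}$.

A \emph{flag} of length $k$ is a sequence of cells $F=(\tau_0\subsetneq\dots\subsetneq\tau_k)$.

\begin{lem}\label{handles}$\mbox{}$
\begin{enumerate}
\item[1.] There is a homogeneous polynomial $P(L,x,\theta)$ which equals the lattice volume of the fiber of $R_\tau(L,\theta)$ over $x\in LK_\tau$, whenever $\ell_\kappa(x)\ge-La_\tau$ and $|\theta-\psi(x)|\le La_\tau$.
\item[2.] Through \eqref{affine}, the set $R_\tau(1,\psi)\cap\{\ell_\kappa\ge0\}$ is a compact subset $R_\tau$ of the open star of $\tau$. These sets tile $B$. Their nonempty intersections are the faces $R_F=R_{\tau_0}\cap\dots\cap R_{\tau_k}$, of codimension $k$, dual to the simplices $F$ of the barycentric subdivision.
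\end{enumerate}
\end{lem}

\begin{proof}
In part 1, the inequalities for the maximal cells $\tau'$ give $x=O(La_\tau)$, and hence $\theta=O(La_\tau)$. So the fiber is a small perturbation of the polytope obtained from $L\tau$ by truncating all its faces in order of increasing dimension. That polytope is simple, and its volume is a polynomial in the positions of its facets.

For part 2, on a maximal cell $\sigma$ meeting $\tau$ put $d_\tau(y)=\langle b_\sigma-b_\tau,y-v\rangle$, with $v\in\sigma\cap\tau$. This function is comparable to the distance from $\tau$. At a given point, consider the cells for which $a_\tau-d_\tau$ is largest. The largest value is nonnegative. If two incomparable cells $\tau,\tau'$ attained it, the point would be within $O(a_\tau+a_{\tau'})$ of $\tau\cap\tau'$, and that cell would give a larger value. So the maximizing cells form a flag. The same comparison with $\tau\cap\sigma$ shows that $\tau$ can be maximizing only on its open star.

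Thus the locus where $\tau$ is maximizing is locally cut out by \eqref{ineq}. It is nonempty, open and closed in the connected set $R_\tau$, and so equals it. Finally, in the chart at a vertex of $\tau_0$, the inequalities between the cells of a flag are linear, with independent normals $b_{\tau_j}-b_{\tau_0}$. This gives the face structure.
\end{proof}

The same data define a modification of $\cX$.

\begin{lem}\label{semistable}
There is a projective modification $\pi:\tX\to\cX$, an isomorphism for $u\ne0$, such that $\tX$ is an orbifold whose central fiber is a reduced normal crossing divisor $\sum_\tau E_\tau$. We have $\pi(E_\tau)=X_\tau$. The nonempty intersections of components are the $E_F=E_{\tau_0}\cap\dots\cap E_{\tau_k}$ for flags $F$. The class $\tw=\pi^*\omega-\sum a_\tau E_\tau$ is ample on the central fiber.
\end{lem}

\begin{proof}
The cone dual to $P_\tau$ is spanned by the \emph{vertical} vectors $\nu_b=s-\langle b,x\rangle$, $b\in\check\tau$, and the \emph{horizontal} rays \eqref{horiz}. The vector $\nu_{b_\tau}$ defines a divisorial valuation centered on $X_\tau$. It is independent of the local model, because $(\cX,X_0+\mathcal D)$ is toroidal at the generic point of $X_\tau$.

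Let $\tX$ be the normalized blowup of the ideal $\{\nu_{b_\tau}\ge Na_\tau\text{ for all }\tau\}$, with $N$ sufficiently divisible. In each local model this is the iterated star subdivision at the $\nu_{b_\tau}$, in order of increasing $\dim\tau$. Since the $a_k$ decrease rapidly, $\tw$ is ample.

A cone of the subdivision which is not horizontal is spanned by $\nu_{b_{\tau_0}},\dots,\nu_{b_{\tau_k}}$ for a flag, together with horizontal rays \emph{belonging to} $\tau_k$. By this we mean rays $\nu_{ij}$ for which $-n_{ij}$ is the slope of $\psi_i$ on a maximal cell containing $\tau_k$, and rays $\ell_\kappa$ which vanish on $\tau_k$.

These vectors are independent. Indeed, take $x$ interior to the cone of $\tau_j$. The monomial $(x,\varphi(x),\psi(x))$ is killed by $\nu_{b_{\tau_j}},\dots,\nu_{b_{\tau_k}}$ and by the horizontal rays in question, but not by $\nu_{b_{\tau_{j-1}}}$. The monomial $u$ is killed by the horizontal rays, which are independent, and $\nu_{b_\tau}(u)=1$. So the cones are simplicial and the central fiber is reduced.
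\end{proof}

Let $T^{\log}$ be the relative log tangent bundle of the orbifold $\tX$, with logarithmic poles along the central fiber only. It restricts to $TX$ on the general fiber. On $E_\tau$ it restricts to $TE_\tau(-\log\partial E_\tau)$, where $\partial E_\tau$ is the intersection with the other components.

\subsection{Computing on a handle}\label{s23}

Fix $\tau$ and write $E=E_\tau$. The rays $\nu_{ij}$ and $\ell_\kappa$ define divisors in $E$ over $X_\tau^\circ$. Let $H_{ij}$ and $D_\kappa$ be their closures. The labels are globally defined, since the local models match the strata. We have
\[
\pi^*Z_i=\sum_jH_{ij},
\]
and $\sum D_\kappa$ is the restriction of the strict transform of $\mathcal D$. The complement of $\partial E$ and of all these divisors is a torus torsor over $X_\tau^\circ\setminus\bigcup Z_i$, with character lattice $Q_\tau$.

\begin{prop}[=part 1 of Proposition \ref{p11}]\label{gamma}
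On $E$ we have
\[
\hG(T^{\log})=\prod_\kappa\Gamma(1+D_\kappa)\prod_i\frac{\prod_j\Gamma(1+H_{ij})}{\Gamma(1+\pi^*Z_i)}.
\]
\end{prop}

\begin{proof}
Give $X_\tau$ the log structure defined by its toric boundary and the $Z_i$. Give $E$ the one defined by $\partial E$, the $H_{ij}$ and the $D_\kappa$. We claim that $\pi:E\to X_\tau$ is log smooth, with trivial relative log cotangent bundle.

Take a local model centered on $X_{\tau'}^\circ$, where $\tau'\subset\tau$. In it, $\pi$ is a dominant toric morphism, and the quotient of the character lattices is $Q_\tau$. Suppose that a function $\psi_{i'}$ of this model has only one slope on the cells containing $\tau$. Then only one ray $\nu_{i'j}$ occurs in the cones containing $\nu_{b_\tau}$. So $g_{i'}$ is a coordinate which splits off from both $E$ and $X_\tau$, and we may omit it from both log structures. The remaining $g_{i'}$ cut out the closure of the locus in $X_\tau^\circ$ where $(\cX,X_0+\mathcal D)$ is not toroidal, which is $\bigcup Z_i$. This proves log smoothness. The logarithmic differentials of monomials give local relative frames indexed by $Q_\tau$. They agree modulo forms pulled back from $X_\tau$, and the claim follows.

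The toric log cotangent bundle of $X_\tau$ is trivial. The residue sequences on $X_\tau$ and on $E$ therefore give, modulo trivial bundles,
\[
[\Omega^1_E(\log\partial E)]=\sum_i\pi^*[\mathcal O_{Z_i}]-\sum_{i,j}[\mathcal O_{H_{ij}}]-\sum_\kappa[\mathcal O_{D_\kappa}].
\]
Hence $[T^{\log}]=\sum[\mathcal O(H_{ij})]+\sum[\mathcal O(D_\kappa)]-\sum[\pi^*\mathcal O(Z_i)]$ modulo trivial bundles.
\end{proof}

For real numbers $h=(h_{ij},h_\kappa)$, put
\[
\psi_i(x;h)=\max_j\big(-\langle n_{ij},x\rangle-h_{ij}\big).
\]
Let $F$ be a flag with $\tau_0=\tau$. Let $K_F\subset K_\tau$ be the face on which \eqref{ineq} is an equality for $\tau'=\tau_1,\dots,\tau_k$. Give $LK_F$ the measure $\mu$ obtained by dividing $dx$ by the covectors $b_{\tau_j}-b_{\tau_0}$, $j=1,\dots,k$.

\begin{prop}[=part 2 of Proposition \ref{p11}]\label{volume}
There is $c_0>0$ such that, for $|h|\le c_0L$,
\begin{multline}\label{vol}
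\int_{E_F}\exp\Big(L\tw+\sum h_{ij}H_{ij}+\sum h_\kappa D_\kappa\Big)\\
=\int_{LK_F\cap\{\ell_\kappa\ge-h_\kappa\}}P\big(L,x,\psi(x;h)\big)\,\mu.
\end{multline}
\end{prop}

\begin{proof}
Introduce further variables $h_{\tau'}$ for $\tau'\supsetneq\tau$, and consider on $E$ the class
\[
A=L\tw+\sum h_{ij}H_{ij}+\sum h_\kappa D_\kappa+\sum h_{\tau'}E_{\tau'}.
\]
It is ample when $|h|\le c_0L$, for $c_0$ small. Suppose first that $L$, the $La_{\tau'}$ and all the $h$ are sufficiently divisible integers. We count the sections of $A$. As $\sum E_{\tau'}$ is principal,
\[
L\tw|_E=L\pi^*\omega+\sum_{\tau'\ne\tau}L(a_\tau-a_{\tau'})E_{\tau'}.
\]

A point $y\in\Lambda_\sigma$ defines a rational section $z^y$ of $\mathcal L^L$ on $X_\sigma$. Write it as $z^{Lv}$ times a character, with $v\in\tau$. At the generic point of $X_\tau$, lift the character to a function with divisor supported on $X_0+\mathcal D$. Multiply by the power of $u$ which makes its order along $E$ zero, and restrict to $E$. This gives a well defined rational section $\tilde z^y$ of $\pi^*\mathcal L^L$.

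By (X3), the valuations of $\tilde z^y$ along $E_{\tau'}$, $H_{ij}$ and $D_\kappa$ are respectively
\[
\langle b_\tau-b_{\tau'},y-Lv\rangle,\qquad\langle n_{ij},x\rangle,\qquad\ell_\kappa(x),
\]
where now $v\in\tau\cap\tau'$. The sections over the torus torsor are the linear combinations of the $\tilde z^y$, with the $g_i$ inverted. All the valuations above respect the grading by $x\in Q_\tau$, so we may fix $x$. The conditions to be a section of $A$ are then as follows.
\begin{itemize}
\item Along $D_\kappa$, we need $\ell_\kappa(x)\ge-h_\kappa$.
\item Along $E_{\tau'}$ with $\tau'\supset\tau$, we need \eqref{ineq} with its right side lowered by $h_{\tau'}$.
\item Along the $H_{ij}$, the order along $Z_i$ must be at least $\psi_i(x;h)$. So the section is $\prod_ig_i^{\psi_i(x;h)}$ times a linear combination of the $\tilde z^y$.
\item Along $E_{\tau'}$ with $\tau'\subset\tau$, the valuation is monomial and takes the value $\langle b_\tau-b_{\tau'},m_{i,v}\rangle$ on $g_i$. So each $y$ occurring in that combination must satisfy \eqref{ineq} with $\theta=\psi(\,\cdot\,;h)$.
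\end{itemize}
Thus $h^0(E,A)$ is the number of lattice points $y$ satisfying these inequalities. By asymptotic Riemann--Roch, $\int_Ee^A$ is the volume of the set they define. By homogeneity and continuity this holds for real $L$ and $h$. Compute the volume fiberwise with Lemma \ref{handles}, and differentiate once in each of $h_{\tau_1},\dots,h_{\tau_k}$ at zero. This gives \eqref{vol}.
\end{proof}

\section{SYZ transformations with singular fibers}\label{s3}

We now describe the mirror in complexified affine coordinates, define $[\alpha]$ and $\cF(\alpha)$, and compare them. From now on $t>0$ and $L=-\log t$. The positive constant $\epsilon$ may decrease from line to line.

\subsection{Coordinates on the Gross--Siebert mirror}\label{s31}

Let $Y_\tau$ be the toric variety of the fan $\Sigma_\tau$. Let $Y_0$ be the union of the $Y_v$, glued along the $Y_\tau$ by the standard toric identifications. On $Y_\tau$ we have the wall-crossing functions $f_i=\sum_jz^{n_{ij}}$. In logarithmic coordinates we write
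\[
f_i(x)=\sum_je^{-\langle n_{ij},x\rangle},\qquad W_\tau(x)=\sum_\kappa e^{-\ell_\kappa(x)}.
\]
We consider a flat analytic family $\cY$ over the $t$-disc, with central fiber $Y_0$, satisfying the following conditions.

\begin{itemize}
\item[(Y1)] Near each point of $Y_\tau^\circ$ it has a local model as in (X3), with $f_i$ in place of $g_i$ and with the monoid
\[
\{(m,s,r)\in\Lambda_\tau^*\oplus\Z\oplus\Z^p:s+\langle m,v\rangle\ge0,\ r_i+\langle m,m_{i,v}\rangle\ge0\text{ for all }v\in\tau\},
\]
the origin being chosen in $\tau$.
\end{itemize}

Each character $z^m$ of $Y_v$ then has local \emph{lifts} $w_v^m$. A lift restricts to $z^m$ on $Y_v$, and is a unit times the monomial for which the inequalities at $v$ are equalities.

\begin{itemize}
\item[(Y2)] For $v,v'\in\tau\subset\sigma$ and $m\in\Lambda_\sigma^*$, at the generic point of $Y_\tau$ we have
\[
\frac{t^{\langle m,v\rangle}w_v^m}{t^{\langle m,v'\rangle}w_{v'}^m}\bigg|_{Y_\tau}=\prod_if_i^{\langle m,\,m_{i,v'}-m_{i,v}\rangle}.
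\]
\item[(Y3)] $\Omega$ is a section of the relative dualizing sheaf which restricts on each $Y_v$ to $d\log z_1\wedge\dots\wedge d\log z_n$, for an oriented basis. $W$ is a holomorphic function which restricts on each $Y_v$ to $\sum_\kappa z^{\ell_\kappa}$.
\end{itemize}

By \eqref{affine}, condition (Y2) does not depend on $\sigma$. For an edge of length one it is the familiar equation $zw=tf$. The condition on $W$ says that its leading term is the Hori--Vafa potential, as in \cite{CPS}. For closed $B$ we take $W=0$.

\begin{nb}\label{exist}
Suppose $\partial B=\emptyset$. Then (Y2) describes the normalized log structure for trivial gluing data \cite[Theorems 3.22 and 5.2]{GS06}. This log space and its Legendre dual have canonical formal smoothings \cite{GS11}, with the local models of \cite[\S2]{GS10}. These smoothings are completions of proper analytic families with the same local models \cite[\S4]{RS}, \cite{Rud18}. So families satisfying (X1)--(X3) and (Y1)--(Y3) always exist. We use nothing else about them. In particular, we need no information on the higher order walls.
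\end{nb}

Choose the lifts multiplicatively in $m$, and define local coordinates $y_v$ on $Y_t$, with values in $\Lambda_{\sigma,\C}/2\pi\ii\Lambda_\sigma$, by
\[
\langle m,y_v\rangle=-\log\big(t^{\langle m,v\rangle}w_v^m\big).
\]
Let $K$ be a compact subset of the open star of $v$. We say that a value of $y_v$ \emph{lies over} $K$ if its real part is within a fixed bounded distance of $LK$, in the chart at $v$. Error terms below are measured in these coordinates, together with their first derivatives.

\begin{lem}\label{charts}
Let $K$ be a compact subset of the open star of $\tau$, and let $v\in\tau$.
\begin{enumerate}
\item[1.] For small $t$ there is a smooth map $j_v$, from the set of points lying over $K$ to $Y_t$, such that
\[
y_v\circ j_v=\mathrm{id}+O(t^\epsilon),\quad j_v^*\Omega=(-1)^ndy+O(t^\epsilon),\quad W\circ j_v=W_\tau(x)+O(t^\epsilon).
\]
\item[2.] Where the $|f_i(x)|e^{-\psi_i(\mathrm{Re}\,x)}$ are bounded away from zero, the map
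\begin{equation}\label{jtau}
y\longmapsto j_v\Big(y+\sum_i\log f_i(x)\,m_{i,v}\Big)
\end{equation}
is independent of $v\in\tau$ up to $O(t^\epsilon)$.
\end{enumerate}
\end{lem}

\begin{proof}
The points $z=e^{-(y_v-Lv)}$ with $y_v$ over $K$ stay in a compact part of $Y_v$. Cover it by finitely many local models, and work in one centered on $Y_{\tau_1}^\circ$, where $\tau\subset\tau_1\subset\sigma$.

Each point $e\in\tau_1$ defines a monomial valuation $\mathrm{ord}_e$, which for a vertex is the order along the corresponding component. Up to a unit, each monomial of the model is $t^sw_v^m$ times nonnegative powers of the $f_i$. So it is $O(t^{\mathrm{ord}_e})$ at points lying over $e$. A holomorphic germ $G$ is a finite combination, with holomorphic coefficients, of monomials occurring in it. Therefore $G=O(t^{\mathrm{ord}_eG})$ over $e$, and $\mathrm{ord}_eG$ is concave in $e$. This gives the following estimate.

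\begin{itemize}
\item[$(*)$] Let $M=t^sw_v^m$. Suppose $\mathrm{ord}_eG\ge\mathrm{ord}_eM$ on $\tau_1$, with strict inequality on the interior of a face $\tau_2$. Then $G/M=O(t^\epsilon)$ over compact subsets of the open star of $\tau_2$.
\end{itemize}

By Cauchy's inequalities in the logarithmic coordinates, the same bound holds for derivatives.

Apply $(*)$ with $M=1$ to functions vanishing on $Y_v$. It shows that the monomials of the model identify the part of $Y_t$ over $K$ with a part of $Y_v$, moving points by $O(t^\epsilon)$. It also shows that the lifts and $\Omega$ agree with their restrictions to $Y_v$ up to a relative error $O(t^\epsilon)$. So $y_v$ has a local inverse, and the formula for $\Omega$ follows from (Y3). Applying $(*)$ to functions vanishing on $Y_\tau$ gives the formula for $W$.

Two holomorphic lifts of $z^m$ have the same orders along the components of $Y_0$, and they agree on $Y_v$. By $(*)$, their ratio is $1+O(t^\epsilon)$. The $m$ with holomorphic lifts generate the lattice. So the local inverses agree up to $O(t^\epsilon)$, and we glue them by a partition of unity. This proves part 1.

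For part 2, let $v'\in\tau$ and let $m$ attain its minimum on $\tau_1$ at $v'$. Such $m$ generate the lattice. Put $r_i=\langle m,m_{i,v}-m_{i,v'}\rangle\ge0$, and consider
\[
G=t^{\langle m,v'\rangle}w_{v'}^m-t^{\langle m,v\rangle}w_v^m\prod_i\Big(\sum_jw_v^{n_{ij}}\Big)^{r_i},\qquad M=t^{\langle m,v\rangle}w_v^m.
\]
Multiply both by some $t^{s_0}w_v^{m_0}$ to make them holomorphic. By (Y2), the hypothesis of $(*)$ holds with $\tau_2=\tau$. Where the $|f_i|$ are bounded below, we conclude that
\[
y_{v'}=y_v+\sum_i\log f_i(x)\,(m_{i,v'}-m_{i,v})+O(t^\epsilon),
\]
which is part 2.
\end{proof}

So $Y_t$ is glued as $B$ is in \eqref{affine}, with $\psi_i$ replaced by $\log f_i$.

\subsection{The transformation of tropical classes}\label{s32}

For a flag $F=(\tau_0\subsetneq\dots\subsetneq\tau_k)$, let $\Li_F$ be the stalk of $\Li$ along the corresponding open simplex. Explicitly, choose $\sigma\supset\tau_k$. Then $\Li_F$ consists of the $\gamma\in\Lambda_\sigma$ killed by those $n_{ij}$ and $\ell_\kappa$ of $\tau_0$ which belong to $\tau_k$. It grows when cells are added to $F$. A class in $H^k(B,\bigwedge^k\Li_\Q)$ is represented by a simplicial cocycle $\alpha_F\in\bigwedge^k\Li_{F,\Q}$, indexed by the flags of length $k$. Put
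\[
r_F(\alpha)=\big\langle(b_{\tau_1}-b_{\tau_0})\wedge\dots\wedge(b_{\tau_k}-b_{\tau_0}),\ \alpha_F\big\rangle.
\]
Each of the next two constructions involves an overall sign depending only on $n$ and $k$. We fix these signs so that \eqref{resX} and \eqref{resY} hold as written.

We first define $[\alpha]$. Take the real oriented blowup of $\tX$ along the $E_\tau$, and let $X^{\log}$ be its part over the central fiber with $\arg u=0$. This space is homeomorphic to $X$, compatibly with the restriction of classes from $\tX$ \cite{Cle}. Let $X_F^{\log}$ be its part over $E_F$.

For $\gamma\in\Li_F$, lift the character $z^\gamma$ of $X_\sigma$ to a unit times a monomial in each local model (X3). The horizontal divisors which meet $E_F$ belong to $\tau_k$, so the lift has order zero along them. It therefore defines a closed form $\vartheta_\gamma=\frac1{2\pi}d\arg z^\gamma$ on $X_F^{\log}$. Another choice of $\sigma$ changes the lift by a power of $u$ and by a unit along the compact connected variety $E_F$, on which that unit is constant. So $\vartheta_\gamma$ is well defined and compatible with restriction.

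Substituting these forms in the $\alpha_F$ gives a \v Cech cocycle of closed $k$-forms, and hence a class $[\alpha]\in H^{2k}(X)$. This class is rational, because the maps $\arg z^\gamma$ take values in circles and are additive in $\gamma$ up to constants.

\begin{lem}
For every $\beta\in H^*(\tX)$,
\begin{equation}\label{resX}
\int_X[\alpha]\,\beta=\sum_Fr_F(\alpha)\int_{E_F}\beta.
\end{equation}
\end{lem}

\begin{proof}
By the \v Cech--de Rham description of integration, the left side is the sum over $F$ of $\int_{X_F^{\log}}\alpha_F(\vartheta)\wedge\beta$. At a general point of $E_F$, take orbifold coordinates $w_j$ with $E_{\tau_j}=\{w_j=0\}$ and $u=w_0\cdots w_k$. The fiber of $X_F^{\log}\to E_F$ is the torus $\sum\arg w_j=0$. On it,
\[
2\pi\vartheta_\gamma=-\sum_{j=1}^k\langle b_{\tau_j}-b_{\tau_0},\gamma\rangle\,d\arg w_j.
\]
Integration over this torus gives $r_F(\alpha)$, up to the overall sign.
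\end{proof}

We turn to $\cF(\alpha)$. For real $x$, the difference $\log f_i-\psi_i$ is bounded. So $R_\tau(L,\log f)$ is a bounded deformation of $LR_\tau$, apart from the directions across $\partial B$. In those directions we keep only the part $W_\tau\le\rho_0$, with $\rho_0$ beyond the support of $\chi$. The cycles below are then relative cycles.

Map $R_\tau(L,\log f)$ to $Y_t$ by \eqref{jtau}. Near any point, the inequalities \eqref{ineq} which are nearly equalities come from a flag. In the coordinates $y_v$, for $v$ in the smallest cell of that flag, they are the same linear inequalities as in Lemma \ref{handles}. By Lemma \ref{charts}, the pieces therefore fit together after a perturbation of size $O(t^\epsilon)$, made with a partition of unity. They form the zero section. We denote its faces by $C_F$.

Let $T_F=\Li_{F,\R}/\Li_F$. On $C_F$, each function $f_i$ of $\tau_0$ equals the sum of its terms belonging to $\tau_k$, up to a relative error $O(t^\epsilon)$. Translation by $2\pi\ii\,T_F$ does not change these terms. So Lemma \ref{charts} still applies after such a translation of $y_v$, for $v\in\tau_0$. After a further perturbation of size $O(t^\epsilon)$, we get compatible maps
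\[
C_F\times T_F\longrightarrow Y_t.
\]

Choose rational polyhedral chains $c_F$ in $T_F$, of dimension equal to the length of $F$, as follows. For length less than $k$, let $c_F=0$. For length $k$, let $c_F$ be a cycle representing $\alpha_F\in H_k(T_F,\Q)$. For a longer flag $F$, the alternating sum of the $c_{F'}$ over its facets $F'$ is a cycle on which all constant forms integrate to zero. This follows from the cocycle condition at the first step, and by induction afterwards. So the sum bounds a chain $c_F$. We correct $c_F$ by a cycle so that constant forms integrate to zero over it as well.

\begin{defn}
The SYZ transformation of $\alpha$ is the $n$-cycle
\[
\cF(\alpha)=\sum_F\pm\,C_F\times c_F
\]
in $Y_t$, where the $C_F$ are oriented as dual cells and the signs, which depend only on the length of $F$, make the boundaries cancel.
\end{defn}

The same induction shows that its homology class is independent of the $c_F$ and of the cocycle representing $\alpha$. Such lifts of tropical cycles go back to \cite{CBM,RS}. The condition on constant forms removes their ambiguity.

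Up to $O(t^\epsilon)$, the form $\Omega$ is constant on $C_F\times T_F$, and $W$ does not depend on the second factor. So only flags of length $k$ contribute to the period. The face $C_F$ is cut out by the covectors $b_{\tau_j}-b_{\tau_0}$. Hence the contraction of $dy$ with $\alpha_F$ restricts on it to $r_F(\alpha)$ times the quotient of $dy$ by these covectors. The shear in \eqref{jtau} preserves $dy$, and all the chains have volume $O(L^n)$. Integrating fiberwise with Lemma \ref{handles}, we obtain
\begin{equation}\label{resY}
\int_{\cF(\alpha)}\chi(\mathrm{Re}\,W)\,\Omega=(2\pi\ii)^k\sum_Fr_F(\alpha)\,I_F+O(t^\epsilon),
\end{equation}
where
\[
I_F=\int_{LK_F}\chi\big(W_{\tau_0}(x)\big)\,P\big(L,x,\log f(x)\big)\,\mu.
\]

\subsection{Periods vs. the Gamma class}\label{s33}

It remains to compare \eqref{resX} and \eqref{resY} flag by flag.

\begin{prop}\label{local}
For every flag $F$,
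\[
I_F=\int_{E_F}e^{L\tw}\,\hG(T^{\log})\,\widehat\chi\Big(\sum_\kappa D_\kappa\Big)+O(t^\epsilon).
\]
\end{prop}

\begin{proof}
Write $\tau=\tau_0$. Let $A(h)$ and $V(h)$ be the left and right sides of \eqref{vol}. Both are defined for all $h$, and both are $O((L+|h|)^n)$. They agree for $|h|\le c_0L$.

For $s\in\R^p$ with $|s|\le1$, substitute
\[
h_{ij}=s_i+\log\xi_{ij},\qquad h_\kappa=\log\xi_\kappa,
\]
and integrate over all positive $\xi$ against the signed measure
\[
d\lambda=\prod_{i,j}e^{-\xi_{ij}}d\xi_{ij}\cdot(-1)^q\chi^{(q)}\Big(\sum_\kappa\xi_\kappa\Big)\prod_\kappa d\xi_\kappa.
\]
In the variables $\log\xi$ this measure has exponentially small tails. Therefore
\begin{equation}\label{avg}
\int V\,d\lambda=\int A\,d\lambda+O(t^\epsilon),
\end{equation}
uniformly in $s$. We compute both sides.

For the right side, use $\int\xi^ae^{-\xi}d\xi=\Gamma(1+a)$. Dirichlet's integral, followed by integration by parts, gives
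\[
\int\prod_\kappa\xi_\kappa^{a_\kappa}\,(-1)^q\chi^{(q)}\Big(\sum\xi_\kappa\Big)\,d\xi=\prod_\kappa\Gamma(1+a_\kappa)\cdot\widehat\chi\Big(\sum a_\kappa\Big).
\]
Expanding these identities at $a=0$, we may substitute cohomology classes for the exponents. Since $\sum_jH_{ij}=\pi^*Z_i$, we get
\begin{equation}\label{avgA}
\int A\,d\lambda=\int_{E_F}e^{L\tw+\sum s_i\pi^*Z_i}\prod_{i,j}\Gamma(1+H_{ij})\prod_\kappa\Gamma(1+D_\kappa)\ \widehat\chi\Big(\sum D_\kappa\Big).
\end{equation}

For the left side, integrate over $\xi$ first, at a fixed $x$. The conditions $\ell_\kappa(x)\ge-h_\kappa$ read $\xi_\kappa\ge e^{-\ell_\kappa(x)}$. So the integral over the $\xi_\kappa$ gives $\chi(W_\tau(x))$. Next,
\[
\psi_i(x;h)=-s_i-\log\min_j\big(\xi_{ij}e^{\langle n_{ij},x\rangle}\big).
\]
The variables $\xi_{ij}e^{\langle n_{ij},x\rangle}$ are independent and exponential, with rates $e^{-\langle n_{ij},x\rangle}$. Their minimum over $j$ is exponential with rate the sum of these, which is $f_i(x)$. So the $\psi_i(x;h)$ have the same joint law as $\log f_i(x)-s_i-\log\xi_i$, for independent exponential variables $\xi_i$ of mean one.

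Define
\[
I(s)=\int_{LK_F}\chi\big(W_\tau(x)\big)\,P\big(L,x,\log f(x)-s\big)\,\mu.
\]
This is a polynomial in $s$ of degree at most $n$, and $I(0)=I_F$. We have shown that
\begin{equation}\label{avgV}
\int V\,d\lambda=\int I(s+\log\xi)\prod_ie^{-\xi_i}d\xi_i=\prod_i\Gamma\Big(1+\frac\partial{\partial s_i}\Big)\,I(s).
\end{equation}

Both \eqref{avgA} and \eqref{avgV} are polynomials in $s$ of degree at most $n$, so \eqref{avg} holds coefficientwise. On such polynomials, $\prod_i\Gamma(1+\partial/\partial s_i)$ is an invertible operator independent of $t$. Apply its inverse and set $s=0$. On \eqref{avgA}, this divides the integrand by $\prod_i\Gamma(1+\pi^*Z_i)$. Proposition \ref{gamma} now gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\widetilde{\mathcal D}$ be the strict transform of $\mathcal D$. The class
\[
\beta=e^{L\tw}\,\hG(T^{\log})\,\widehat\chi(\widetilde{\mathcal D})\in H^*(\tX)
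\]
restricts to $t^{-\omega}\hG_X\widehat\chi(D)$ on $X$. By \eqref{resY}, Proposition \ref{local} and \eqref{resX},
\begin{align*}
\int_{\cF(\alpha)}\chi(\mathrm{Re}\,W)\,\Omega
&=(2\pi\ii)^k\sum_Fr_F(\alpha)\int_{E_F}\beta+O(t^\epsilon)\\
&=(2\pi\ii)^k\int_X[\alpha]\,t^{-\omega}\,\hG_X\,\widehat\chi(D)+O(t^\epsilon).
\end{align*}
This is part 2. Part 1 is the case $W=0$, $D=0$, $\chi(0)=1$.
\end{proof}

\section{Examples}\label{s4}

\noindent\textbf{Example 1. Toric Fano manifolds.} Let $B$ be the moment polytope $\{\langle y,v_\kappa\rangle\ge\lambda_\kappa\}$ of $X$, with its faces as cells. Take $\cX$ to be the trivial family, and $\cY$ the toric variety of the cone over $B$. Then $W=\sum t^{-\lambda_\kappa}z^{v_\kappa}$ is the superpotential of \cite{CL}. Theorem \ref{main} recovers the leading term
\[
\int_{(\R_{>0})^n}e^{-W}\Omega\ \sim\ \int_Xt^{-\omega}\prod_\kappa\Gamma(1+D_\kappa)
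\]
of Iritani's formula \cite{Ir09}. In \cite{CL}, $k$ copies of a basic disc of area $a$ are counted with the Poisson weight $e^{-ka}/k!$. The variables $\xi_\kappa$ of Subsection \ref{s33} are the first arrival times of the corresponding Poisson processes. The variables $\xi_{ij}$ extend this picture to the singular fibers.\\

\noindent\textbf{Example 2. Surfaces.} Let $\tau$ be an edge containing a focus-focus point. Then $f=1+e^{-x}$, and $E_\tau$ contains two curves $H_0,H_1$ meeting in one point. We have
\[
\frac{\Gamma(1+H_0)\Gamma(1+H_1)}{\Gamma(1+H_0+H_1)}=1-\zeta(2)H_0H_1.
\]
On the mirror side, the area of the handle drops by $\int_\R(\log f-\psi)\,dx=\zeta(2)$, as observed in \cite{AGIS}. For a K3 surface, the period of $\cF(1)$ is $\frac12\omega^2L^2-24\zeta(2)+O(t^\epsilon)$.\\

\noindent\textbf{Example 3. Calabi--Yau threefolds.} Here $X$ is smooth, and $\hG_X=1-\zeta(2)c_2-\zeta(3)c_3$. Up to $O(t^\epsilon)$, the periods over $\cF(1)$, and over $\cF(\alpha)$ for $k=1,2,3$, are
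\begin{gather*}
\tfrac16\,\omega^3L^3-\zeta(2)\,(c_2\cdot\omega)L-\zeta(3)\,e(X),\\
2\pi\ii\,\big(\tfrac12(\omega^2\cdot[\alpha])L^2-\zeta(2)\,c_2\cdot[\alpha]\big),\\
(2\pi\ii)^2(\omega\cdot[\alpha])L,\qquad(2\pi\ii)^3\textstyle\int_X[\alpha].
\end{gather*}
So the term $\zeta(3)e(X)$ of \cite{CdGP} occurs for every simple Gross--Siebert threefold, whether or not it lies in a toric variety as a complete intersection.

Proposition \ref{gamma} shows where this term comes from. An edge whose function $\psi$ has three slopes contributes $-\zeta(3)H_0H_1H_2=-\zeta(3)$. A two-dimensional cell whose monodromy polytope is a triangle contributes $\zeta(3)Z^2=\zeta(3)$. These are the two kinds of vertices of the discriminant, over which the SYZ fibers of $X$ have Euler characteristics $1$ and $-1$. As a check, for the second kind the mirror side gives directly
\[
\frac12\int_\R\big(\log^2(1+e^{-x})-\max(0,-x)^2\big)\,dx=\zeta(3).
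\]

\section{Discussions}\label{s5}

We close with the limits of what has been proved.

Like \eqref{conj}, Theorem \ref{main} concerns the part of a period which is polynomial in $\log t$. The remaining terms should be given by genus zero Gromov--Witten invariants of $X$. They depend on the higher order walls, which our argument ignores. For the same reason we say nothing about the Gamma conjectures I and II of \cite{GGI}, which concern the irregular singularity of the quantum connection; see \cite{HKLS} for recent progress on those. We also do not show that $\cF(\alpha)$ is the class predicted by a homological mirror equivalence.

In dimension four and higher, there may be tropical cycles whose framing is invariant under the monodromy without being a sum of products of invariant vectors. Their lifts to $Y_t$ pass through the critical points of the singular fibers, where Lemma \ref{charts} does not apply. Treating them would give all tropical $(k,k)$-classes in every dimension.

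Finally, for an arbitrary maximal semistable degeneration, $\int_Xt^{-\omega}\hG_X$ is still a sum over the components, and these are log Calabi--Yau pairs. This suggests that the general Gamma conjecture reduces to an analog of Proposition \ref{local} for such pairs. Simplicity entered our proof by making each component a torus fibration over a toric variety, degenerating along transverse hypersurfaces. We do not know how to prove the analog without it.

\end{document}
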